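\documentclass[11pt,oneside]{article}
\usepackage[margin=20truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\divx}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\bar\sigma}

\title{Gradient H\"older continuity for the $(1,p)$-Laplace system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that weak solutions of the stationary $(1,p)$-Laplace system in two variables are locally $C^{1,\alpha}$, across the facet. This holds for every $p\in(1,\infty)$, any number of components, and a force in $L^q$ with $q>2$. For systems, the gradient was known to be continuous. The proof does not truncate the gradient. Instead, we show that a second-order energy, which measures variation along the level lines, cannot concentrate at a point. The main tool is a Caccioppoli inequality relative to a flux that is constant along a family of straight lines. By duality, the flux of the homogeneous widely degenerate system in the plane is also H\"older continuous.
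\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^2$ be open, $N\ge1$ and $1<p<\infty$. We study maps $u\colon\Omega\to\R^N$ that solve
\begin{equation}\label{eq}
-\divx\Big(\frac{Du}{|Du|}+|Du|^{p-2}Du\Big)=f\quad\text{in }\Omega,
\end{equation}
where $|\cdot|$ is the Frobenius norm and $f\in L^q(\Omega)^N$ with $q\in(2,\infty]$. The ratio of the extreme eigenvalues of the linearized system grows like $|Du|^{1-p}$ near the \emph{facet} $\{Du=0\}$. Tsubouchi proved that $Du$ is nevertheless continuous, for the stationary system in \cite{T2} and for the parabolic one in \cite{T3}. The latter paper records H\"older continuity of $Du$ as an open problem, already for stationary solutions. We solve this problem for the stationary system in two variables.

\subsection{Sources of the problem}
The energy density $|\xi|+|\xi|^p/p$ occurs with $p=2$ in the theory of Bingham fluids \cite{DL}, and with $p=3$ in models of crystal surfaces \cite{Sp}. Its Legendre transform $(|\xi|-1)_+^{p'}/p'$, where $p'=p/(p-1)$, leads to the widely degenerate system
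\begin{equation}\label{dual}
\divx\Big((|Dv|-1)_+^{p'-1}\frac{Dv}{|Dv|}\Big)=0
\end{equation}
of congested transport. In the plane, (\ref{dual}) and the homogeneous form of (\ref{eq}) are linked by a stream function.

\subsection{Earlier work and the method}
Without the one-Laplacian, $C^{1,\alpha}$ regularity for systems goes back to Uhlenbeck \cite{U}. With it, gradient continuity was obtained by Fuchs and Seregin for planar Bingham flows \cite{FS}, by Giga and Tsubouchi for convex solutions \cite{GT}, and by Tsubouchi in general \cite{T1,T2,T3}. For (\ref{dual}), continuity of $(|Dv|-1)_+$ is due to Santambrogio and Vespri \cite{SV} and Colombo and Figalli \cite{CF} in the scalar case, and to B\"ogelein, Duzaar, Giova and Passarelli di Napoli \cite{BDGP} for systems. The H\"older question for widely degenerate problems is raised in \cite{St}, and second-order estimates are in \cite{ISV}. See \cite{DS,LL} for $C^1$ results on general scalar equations in the plane.

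The proofs in \cite{BDGP,T1,T2,T3} truncate the gradient at distance $\delta$ from the degenerate set. They give H\"older exponents that depend on $\delta$, and this information is lost as $\delta\to0$.

Our concern is the case $N\ge2$, which has two additional difficulties. There is no comparison principle. Moreover, near a small matrix of rank one, the linearized system has two geometries at once. One component diffuses mainly along the level lines. The others diffuse in all directions, with the unbounded conductivity $1/|Du|$. No choice of intrinsic cylinders fits both.

We use ordinary discs and change the energy instead. In the second-order energy $\F$ of (\ref{defF}), derivatives across the level lines carry a small weight. We show that a fixed fraction of $\F$ always lies outside a small concentric disc. Suppose this fails. Then the level lines are nearly straight, because a curve crosses a small disc in a short length. As they do not cross each other, they stay close to a Lipschitz family of straight lines. The flux is then close to a field that is constant on each line, and a Caccioppoli inequality relative to that field gives a contradiction.

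Several ingredients are borrowed. The iteration is Widman's hole filling \cite{W}. The identity for $\divx X$ in Lemma \ref{lem:X} is Uhlenbeck's. We test it with a tilt function, as is done with the stability inequality for minimal hypersurfaces \cite{SS}. Lemma \ref{lem:rigid} is a quantitative relative of the rigidity of divergence-free fields with maximal normal trace, studied by Leonardi and Saracco \cite{LS}.

\subsection{Notation and weak solutions}
$B_r$ is the disc of radius $r$ centered at the origin, unless another center is indicated. For a unit vector $e$, we write $\nu$ for its rotation by $\pi/2$, and $u_e=(Du)e$. Likewise, $Z_e=Ze$ and $G_{e\nu}=e\cdot G\nu$ for matrices $Z$ and $G$. In $(\partial_e\sigma)\nu$, only $\sigma$ is differentiated. The Jacobian
\[
\{g,h\}=\partial_1g\,\partial_2h-\partial_2g\,\partial_1h=\partial_eg\,\partial_\nu h-\partial_\nu g\,\partial_eh
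\]
is applied entrywise when $g$ is a matrix. Integrals over curves are taken with respect to arclength, unless $dx_1$ is written.

\begin{definition}
A map $u\in W^{1,p}_{\rm loc}(\Omega)^N$ is a \emph{weak solution} of (\ref{eq}) if there is a measurable $Z\colon\Omega\to\R^{N\times2}$ with $|Z|\le1$ and $Z:Du=|Du|$ a.e., such that the \emph{flux} $\sigma=Z+|Du|^{p-2}Du$ satisfies $-\divx\sigma=f$ in the sense of distributions.
\end{definition}

\subsection{Main results and outline}
\begin{theorem}\label{main}
Let $\Omega\subset\R^2$, $N\ge1$, $1<p<\infty$ and $2<q\le\infty$. There is $\alpha=\alpha(N,p,q)\in(0,1)$ such that every weak solution of (\ref{eq}) with $f\in L^q(\Omega)^N$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)^N$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega\subset\R^2$, and let $v\in W^{1,p'}_{\rm loc}(\Omega)^N$ be a weak solution of (\ref{dual}). Then the flux $(|Dv|-1)_+^{p'-1}Dv/|Dv|$ and the truncated gradient $(|Dv|-1)_+Dv/|Dv|$ are locally H\"older continuous, with exponents depending only on $N$ and $p$.
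\end{corollary}

We make no claim about the best exponent. The proof uses that level sets are curves. It does not settle the H\"older question for systems in three or more space variables, nor for the parabolic system of \cite{T3}.

Section \ref{sec:pre} collects known results and pointwise inequalities. Section \ref{sec:en} states the decay estimate for $\F$ and proves the Caccioppoli inequality. The decay estimate is proved in Sections \ref{sec:nd} and \ref{sec:deg}. Section \ref{sec:end} deduces the main results.

\section{Preliminaries}\label{sec:pre}
\subsection{Known regularity}
We use the following result; see \cite[Theorem 1.2]{T2}, and also \cite[Section 9]{T3}.

\begin{theorem}[Tsubouchi]\label{known}
Let $u$ be a weak solution of (\ref{eq}) with $f\in L^q$, $q>2$. Then $Du$ is continuous. If $\Omega=B_1$, $f=0$ and $\|Du\|_{L^p(B_1)}\le U$, then $\sup_{B_{1/2}}|Du|\le C(N,p,U)$.
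\end{theorem}

Near a point where $Du\ne0$, the map $u$ is thus a $C^1$ solution of a smooth, strongly elliptic system. By the classical theory \cite{Gi}, it is of class $C^{1,\gamma}$ there for every $\gamma<1-2/q$, and it is smooth there if $f=0$.

\emph{Until the end of Section \ref{sec:deg}, $u$ is a weak solution in $B_2$ with $f=0$ and $|Du|\le M$.} The symbols $\lesssim$, $\approx$ and $O(\cdot)$ hide constants that depend only on $N$, $p$ and $M$.

\subsection{Pointwise inequalities}
Put $w=|Du|$, $s=w^{p-1}$ and $P=\{w>0\}$. The flux is bounded and divergence free, and $|\sigma|\le1$ off $P$. On the open set $P$ we have $Z=Du/w$ and $\sigma=(1+s)Z$. There we define
\[
\ell=\log w,\qquad G=Z^TZ,\qquad \lambda=(\det G+s)^{1/2},\qquad E=(|DZ|^2+s|\nabla\ell|^2)^{1/2}.
\]
Thus $\lambda$ is small exactly when $Du$ is small and nearly of rank one. For a unit vector $e$, set
\[
\lambda_e=(|Z_e|^2+s)^{1/2},\qquad E_e=(|\partial_eZ|^2+s|\partial_e\ell|^2)^{1/2},\qquad H_e=E_e+\lambda_eE,\qquad H=\min_{|e|=1}H_e.
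\]
Let $e_*$ be a unit eigenvector for the smaller eigenvalue of $G$, with rotation $\nu_*$. Since $\operatorname{tr}G=1$,
\[
\det G\le|Z_{e_*}|^2\le2\det G,\qquad |Z_{\nu_*}|^2\ge\tfrac12,\qquad Z_{e_*}\cdot Z_{\nu_*}=0.
\]
In particular $\lambda\le\lambda_e$ for all $e$. Finally, let
\[
\omega=w\,(Z_e\otimes Z_\nu-Z_\nu\otimes Z_e).
\]
This matrix does not depend on $e$, and $|\omega|\lesssim w\lambda$. Integrals that contain these quantities are taken over $P$.

\begin{lemma}\label{lem:pt}
At each point of $P$, for all unit vectors $e,e',k$,
\begin{gather}
|\det(e,e')|\le|Z_e|+|Z_{e'}|,\qquad \lambda E\le H\lesssim E,\qquad H_e\lesssim H+\lambda_eE,\label{p1}\\
|\partial_{e_*}\ell|+\lambda|\nabla\ell|\lesssim E,\qquad \lambda|\partial_e\ell|\lesssim\lambda_eE,\label{p2}\\
|\partial_e\sigma|+|\partial_e\lambda|\lesssim E_e,\qquad |Z_\nu\cdot(\partial_k\sigma)\nu|\lesssim\lambda_eE_k,\label{p3}\\
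|\nabla\omega|+|\nabla(\lambda^2Du)|\lesssim wH,\qquad |\partial_e(\lambda^2Du)|\lesssim w\lambda H_e.\label{p4}
\end{gather}
Consequently,
\begin{equation}\label{var}
|\partial_eZ|+|\partial_e\sigma|+|\partial_e\lambda|+\lambda|\partial_e\ell|\lesssim
\begin{cases}H&\text{if }|Z_e|\lesssim\lambda,\\ H/\lambda&\text{for every }e.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in (\ref{p1}) follows by writing $Z$ in the basis $e,e'$ and using $|Z|=1$. It gives $E_e\le E_{e'}+C(\lambda_e+\lambda_{e'})E$. Minimizing over $e'$ yields the last inequality in (\ref{p1}). The middle one is clear.

The symmetry of $D^2u$ reads
\[
(\partial_e\ell)Z_\nu-(\partial_\nu\ell)Z_e=(\partial_\nu Z)e-(\partial_eZ)\nu.
\]
For $e=e_*$, the two terms on the left are orthogonal. Together with $\sqrt s\,|\nabla\ell|\le E$, this gives the first part of (\ref{p2}). The second part follows because $|e\cdot\nu_*|\le\sqrt2\,|Z_e|$.

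For (\ref{p3}), note that $\lambda$ is the length of $(Z_1\wedge Z_2,\sqrt s)$ and that $|\partial_ks|\lesssim\sqrt s\,E_k$. Note also that $|Z|=1$ implies $Z_\nu\cdot(\partial_kZ)\nu=-Z_e\cdot(\partial_kZ)e$.

The bounds on $\lambda^2Du$ follow from (\ref{p2}) and (\ref{p3}). To estimate $\nabla\omega$ at a point, freeze $e=e_*$ at that point and write $a\wedge b=a\otimes b-b\otimes a$. Then
\[
\partial_e\omega=w\,\partial_e(Z_e\wedge Z_\nu)+\omega\,\partial_e\ell,\qquad
\partial_\nu\omega=\partial_\nu(u_e\wedge Z_\nu)=w\,\partial_eZ_\nu\wedge Z_\nu+u_e\wedge\partial_\nu Z_\nu.
\]
In the second formula we used $\partial_\nu u_e=\partial_e(wZ_\nu)$ and $Z_\nu\wedge Z_\nu=0$. Both expressions are $O(wH_{e_*})=O(wH)$. Finally, (\ref{var}) follows from (\ref{p1})--(\ref{p3}).
\end{proof}

\subsection{The differentiated system}
On $P$, define the vector fields $X_e=(\partial_e\sigma)^Tu_e$ and $X=X_e+X_\nu$. The field $X$ does not depend on $e$. The equation reads $(\partial_e\sigma)e+(\partial_\nu\sigma)\nu=0$. Hence, for any function $\phi$,
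\begin{equation}\label{jac}
X_e\cdot\nabla\phi=(u_e\otimes\nu):\{\sigma,\phi\},\qquad X\cdot\nabla\phi=Du^\perp:\{\sigma,\phi\}.
\end{equation}
Here $Du^\perp=u_e\otimes\nu-u_\nu\otimes e$ is $Du$ multiplied by a fixed rotation.

\begin{lemma}\label{lem:X}
On $P$ we have $\partial_e\sigma:\partial_eDu\approx wE_e^2$, $\divx X\approx wE^2$, $X\cdot\nabla w\ge0$, and
\begin{equation}\label{Xb}
|X\cdot\nabla\phi|\lesssim wE\,(|\partial_e\phi|+\lambda_e|\nabla\phi|),\qquad |X_e\cdot\nabla\ell|\lesssim wE^2.
\end{equation}
Moreover, for $\eta\in C_c^\infty(B_2)$,
\begin{equation}\label{cac0}
\int\eta^2wE^2\,dx\lesssim\int w|\nabla\eta|^2\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Direct computation gives
\begin{gather*}
\partial_e\sigma:\partial_eDu=w(1+s)|\partial_eZ|^2+(p-1)ws|\partial_e\ell|^2,\qquad \divx X=\sum_{k=1}^2\partial_k\sigma:\partial_kDu,\\
X=(1+s)A\nabla w,\qquad A=I-G+\frac{(p-1)s}{1+s}\,G.
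\end{gather*}
The matrix $A$ is bounded and nonnegative, and $A_{\nu\nu}\lesssim\lambda_e^2$. By (\ref{p2}), $A\nabla\ell\cdot\nabla\ell\lesssim E^2$. The first bound in (\ref{Xb}) now follows from the Cauchy--Schwarz inequality.

For the second bound, expand $\nabla\ell$ and $e$ in the frame $(e_*,\nu_*)$. By (\ref{p3}), $|u_e\cdot(\partial_e\sigma)\nu_*|\lesssim w\lambda E$. Then apply (\ref{p2}).

Let $\chi_k(w)=\min\{1,(w/k-1)_+\}$. Since $w$ is continuous, $\eta^2\chi_k(w)$ has compact support in $P$. Test $\divx X$ with this function, drop the term containing $X\cdot\nabla w$, and use (\ref{Xb}). Letting $k\to0$ gives (\ref{cac0}).
\end{proof}

The same cutoff justifies integration by parts across the facet. Let $V$ be a locally Lipschitz vector field on $P$ that vanishes near $\partial B_2$. Since $|w\chi_k'(w)|\le2\cdot\mathbf 1_{\{k<w<2k\}}$,
\begin{equation}\label{ibp}
\divx V,\ V\cdot\nabla\ell\in L^1(P)\quad\Longrightarrow\quad\int_P\divx V\,dx=0.
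\end{equation}
By (\ref{p2}), (\ref{Xb}) and (\ref{cac0}), this covers every use of the divergence theorem on $P$ below. Recall also that a continuous function that vanishes off $P$, and whose gradient is in $L^2(P)$, is of class $W^{1,2}$.

\section{Energy estimates}\label{sec:en}
\subsection{The decay estimate}
Our energy is
\begin{equation}\label{defF}
\F(r)=\int_{B_r}wH^2\,dx,\qquad 0<r\le1.
\end{equation}
It is finite by (\ref{cac0}). It is invariant under the scaling $u\mapsto u(R\,\cdot)/R$, which preserves the system and the bound $M$.

\begin{proposition}\label{decay}
There is $\eps=\eps(N,p,M)\in(0,1)$ such that $\F(\eps^2)\le(1-\eps^2)\F(1)$.
\end{proposition}

\subsection{A Caccioppoli inequality relative to a layered flux}
\begin{lemma}\label{lem:cac}
Let $S\subset B_1$ be open. Let $e$ be a Lipschitz unit vector field on $S$ and $\bs$ a Lipschitz $\R^{N\times2}$-valued field on $S$. Assume that $\partial_ee=0$ and $\partial_e\bs=0$ a.e. Put
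\[
\Theta^2=G_{e\nu}^2+(G_{ee}-\tfrac12)_+^2.
\]
Then, for all $\eta\in C_c^\infty(S)$,
\[
\int\eta^2wH^2\,dx\lesssim\int w\big(\Theta^2+|\sigma-\bs|^2\big)|\nabla\eta|^2\,dx
+\int\eta^2w\big(\lambda_e^2|\nabla e|^2+|(\partial_\nu\bs)\nu|^2+\lambda^2|\nabla\bs|^2\big)\,dx.
\]
\end{lemma}

Note that the full gradient of $\bs$ appears only with the weight $\lambda^2$.

\begin{proof}
Write $\phi=\eta^2$ and $\partial_\nu e=\vartheta\nu$, so that $|\vartheta|=|\nabla e|$.

\emph{Step 1: derivatives along $e$.} Using $\divx\sigma=0$, we find
\[
\divx X_e=\partial_e\sigma:\partial_eDu+\vartheta\big(u_\nu\cdot(\partial_e\sigma)\nu-u_e\cdot(\partial_e\sigma)e\big).
\]
By (\ref{p3}), the last term is $O(|\vartheta|w\lambda_eE_e)$. Therefore
\begin{equation}\label{s1}
\int\phi\,wE_e^2\lesssim\int\phi\,w\lambda_e^2\vartheta^2+\Big|\int X_e\cdot\nabla\phi\Big|.
\end{equation}

\emph{Step 2: the remaining derivatives.} Let $g(y)=y(1-y)+(y-\frac12)_+^2$. This function is nondecreasing, and $g(y)\approx y$ on $[0,1]$. Set $\psi=g(G_{ee})+s$. Since $G_{ee}G_{\nu\nu}=\det G+G_{e\nu}^2$,
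\[
\psi=\lambda^2+\Theta^2\approx\lambda_e^2.
\]
From $G_{ee}=1-|\sigma\nu|^2/(1+s)^2$ we see that $\nabla\psi$ is the sum of a nonnegative multiple of $\nabla w$ and a bounded multiple of $\nabla|\sigma\nu|^2$. By (\ref{p3}) and the equation,
\[
\big|\partial_e|\sigma\nu|^2\big|\lesssim\lambda_eE_e,\qquad
\big|\partial_\nu|\sigma\nu|^2\big|=2\big|\sigma\nu\cdot\big((\partial_e\sigma)e+\vartheta\,\sigma e\big)\big|\lesssim E_e+\lambda_e|\vartheta|.
\]
So Lemma \ref{lem:X} gives $-X\cdot\nabla\psi\le Cw\lambda_eE\,(E_e+\lambda_e|\vartheta|)$. Test $\divx X$ with $\psi\phi$, apply Young's inequality, and use (\ref{s1}). The result is
\begin{equation}\label{s2}
\int\phi\,wH_e^2\lesssim\int\phi\,w\lambda_e^2\vartheta^2+\Big|\int X_e\cdot\nabla\phi\Big|+\Big|\int\psi X\cdot\nabla\phi\Big|.
\end{equation}

\emph{Step 3: removing the tilt.} Define
\[
\Gamma_1=\frac{(\omega Z_\nu)\otimes\nu}{\max\{G_{\nu\nu},1/2\}},\qquad\Gamma_2=\lambda^2Du^\perp.
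\]
Here $\omega Z_\nu=w(G_{\nu\nu}Z_e-G_{e\nu}Z_\nu)$. Where $G_{ee}\le\frac12$, it follows that
\[
u_e\otimes\nu-\Gamma_1=w\,\frac{G_{e\nu}}{G_{\nu\nu}}\,Z_\nu\otimes\nu.
\]
Where $G_{ee}>\frac12$, this difference is $O(w\Theta)$ and $\lambda_e\approx1$. By (\ref{jac}), (\ref{p3}) and $\Theta\lesssim\lambda_e$,
\begin{equation}\label{s3}
\big|X_e\cdot\nabla\phi-\Gamma_1:\{\sigma,\phi\}\big|+\big|\psi X\cdot\nabla\phi-\Gamma_2:\{\sigma,\phi\}\big|\lesssim w\,\Theta\,\lambda_eE\,|\nabla\phi|.
\end{equation}

\emph{Step 4: subtracting $\bs$.} We have $|\Gamma_i|\lesssim w\lambda$. Moreover, (\ref{p4}) gives
\[
|\nabla\Gamma_i|\lesssim w(H+\lambda|\vartheta|),\qquad |\partial_e\Gamma_1|\lesssim wH,\qquad |\partial_e\Gamma_2|\lesssim w\lambda H_e.
\]
Extended by zero, $\Gamma_i$ is of class $W^{1,2}$. Integrating by parts and using $\partial_e\bs=0$,
\[
\int\Gamma_i:\{\sigma,\phi\}=-\int\sigma:\{\Gamma_i,\phi\}
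=-\int(\sigma-\bs):\{\Gamma_i,\phi\}+\int\phi\,\partial_\nu\bs:\partial_e\Gamma_i.
\]
As $\nu$ is constant along $e$, the matrix $\partial_e\Gamma_1$ has the form $\xi\otimes\nu$. It is therefore paired only with $(\partial_\nu\bs)\nu$. Hence
\[
\Big|\int\Gamma_i:\{\sigma,\phi\}\Big|\lesssim\int w|\sigma-\bs|(H+\lambda|\vartheta|)|\nabla\phi|
+\int\phi\,wH_e\big(|(\partial_\nu\bs)\nu|+\lambda|\nabla\bs|\big).
\]
Insert this and (\ref{s3}) into (\ref{s2}). Since $H\le H_e$ and $\lambda_eE\le H_e$, Young's inequality completes the proof.
\end{proof}

\subsection{Level arcs under concentration}
We prove Proposition \ref{decay} by contradiction. Write $\F=\F(1)$, and suppose that for some small $\eps$
\begin{equation}\label{conc}
\F>0,\qquad\F-\F(\eps^2)\le\eps^2\F.
\end{equation}
We shall deduce that
\begin{equation}\label{goal}
\F(\eps^2)\lesssim\eps\F,
\end{equation}
which contradicts (\ref{conc}) if $\eps$ is small enough.

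Let $\varpi=\eps^2$ on $B_{\eps^2}$ and $\varpi=1$ elsewhere. Consider an arc $\Sigma\subset P\cap B_1$ whose tangent stays within angle $\pi/4$ of a fixed direction. It meets $B_{\eps^2}$ in length $O(\eps^2)$. By the Cauchy--Schwarz inequality and (\ref{conc}),
\begin{equation}\label{short}
\Big(\int_\Sigma H\Big)^2\lesssim\int_\Sigma\varpi H^2,\qquad\qquad\int_{B_1}\varpi wH^2\,dx\le2\eps^2\F.
\end{equation}

For $x\in P\cap B_{1/4}$, let $j$ be the least index with $|\nabla u^j(x)|\ge w(x)/\sqrt N$. Follow the level curve of $u^j$ from $x$ in both directions, within $P$. In each direction, stop at length $1/2$, or earlier if $|Z-Z(x)|$ reaches $1/(10\sqrt N)$. Call the resulting arc $\Sigma_x$, and put
\[
d(x)=\int_{\Sigma_x}H,\qquad\delta(x)=\lambda(x)+d(x).
\]
On $\Sigma_x$ we have $|\nabla u^j|\approx w$, and the tangent $e$ turns by less than $\pi/4$. Since $Z_e^j=0$, we have $|Z_e|\,|Z_\nu^j|\le\sqrt{\det G}$. Thus $|Z_e|\lesssim\lambda$, and the first case of (\ref{var}) applies along $\Sigma_x$.

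By (\ref{p2}), $|\partial_e\ell|\lesssim E$ on $\Sigma_x$. By (\ref{cac0}) and the coarea formula, $\int_{\Sigma_x}E^2<\infty$ for a.e.\ $x$. For such $x$, the arc does not approach the facet. On the exceptional null set we put $d=\infty$. We conclude that
\begin{equation}\label{arc}
|Z-Z(x)|+|\sigma-\sigma(x)|+|\lambda-\lambda(x)|\lesssim d(x)\quad\text{on }\Sigma_x.
\end{equation}
In particular, both halves of $\Sigma_x$ have full length $1/2$ when $d(x)$ is small.

\begin{lemma}\label{lem:d}
Under (\ref{conc}), $\displaystyle\int_{B_{1/4}}wd^2\,dx\lesssim\eps^2\F$.
\end{lemma}

\begin{proof}
Fix $j$ and consider the points $x$ with that index. On a level set of $u^j$, a given point belongs to $\Sigma_x$ only for $x$ in a set of length at most $1$. By the coarea formula, (\ref{short}) and Fubini's theorem, these points contribute at most
\[
C\int_\R\int_{\{u^j=t\}\cap P\cap B_1}\varpi H^2\;dt\le C\int_{B_1}\varpi wH^2\,dx\lesssim\eps^2\F.\qedhere
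\]
\end{proof}

Let $c_1=c_1(N,p,M)>0$ be a small constant, to be fixed in Section \ref{sec:lines}. A point $x\in P\cap B_{c_1}$ is called \emph{flat} if $\delta(x)\le c_1$.

\section{The non-degenerate case}\label{sec:nd}
\begin{lemma}\label{lem:nd}
There is $c_2=c_2(N,p,M,c_1)\in(0,c_1/2)$ with the following property. Assume (\ref{conc}) with $\eps$ small. If some $x\in P\cap B_{c_1}$ satisfies
\[
\lambda(x)\ge c_1/2,\qquad d(x)\le c_2,\qquad w(x)\ge\eps\F,
\]
then (\ref{goal}) holds.
\end{lemma}

\begin{proof}
Choose $c_3>0$, depending on $N,p,M,c_1$, such that $w\approx w(x)$ and $\lambda\ge c_1/4$ on the set
\[
U=\{|Du-Du(x)|<c_3w(x)\}.
\]
On $U$, Lemma \ref{lem:pt} gives $|D^2u|\lesssim wH$ and $|\nabla\sigma|\lesssim H$. If $c_2$ is small, then (\ref{var}) gives $|Du-Du(x)|\le c_3w(x)/2$ on $\Sigma_x$. Also, $\Sigma_x$ meets every circle $\partial B_r$ with $1/8<r<1/4$.

By (\ref{conc}), one of these circles satisfies $\int_{\partial B_r}wH^2\lesssim\eps^2\F$. On it, the variation of $\min\{|Du-Du(x)|/w(x),\,c_3\}$ is at most
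\[
C\int_{\partial B_r\cap U}H\lesssim\big(\eps^2\F/w(x)\big)^{1/2}\le\eps^{1/2}.
\]
Hence $\partial B_r\subset U$ for small $\eps$.

Let $\mathbf n$ be the outer normal of $B_r$. As $\divx\sigma=0$, each $(\partial_k\sigma)\mathbf n$ is, up to sign, the tangential derivative of a column of $\sigma$. Its integral over the circle therefore vanishes, and
\[
\F(r)\lesssim\int_{B_r}\divx X\,dx=\sum_{k=1}^2\int_{\partial B_r}\partial_ku\cdot(\partial_k\sigma)\mathbf n
\lesssim\osc_{\partial B_r}Du\int_{\partial B_r}|\nabla\sigma|\lesssim\int_{\partial B_r}wH^2\lesssim\eps^2\F.\qedhere
\]
\end{proof}

\section{The degenerate case}\label{sec:deg}
We now assume that no point satisfies the hypotheses of Lemma \ref{lem:nd}. Then every non-flat point of $P\cap B_{c_1}$ has $d>c_2$ or $w<\eps\F$. Define $R_0=d$ at flat points and $R_0=1$ at the other points. By Lemma \ref{lem:d},
\begin{equation}\label{R0}
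\int_{B_{c_1}}wR_0^2\,dx\lesssim\eps\F.
\end{equation}
If there is no flat point, (\ref{goal}) follows from (\ref{R0}) and (\ref{cac0}). So assume that there is one. We shall construct $e$ and $\bs$ for which the right-hand side in Lemma \ref{lem:cac} is $O(\eps\F)$.

\subsection{A family of straight lines}\label{sec:lines}
Let $x$ be flat. By (\ref{arc}), $\lambda\lesssim\delta(x)$ on $\Sigma_x$. By (\ref{arc}) and (\ref{p1}), the tangents of $\Sigma_x$ make an angle $O(\delta(x))$ with the line $T_x=x+\R e_*(x)$. If $c_1$ is small, any two flat points satisfy
\begin{equation}\label{nocross}
\angle(T_x,T_{x'})\lesssim\operatorname{dist}(x',T_x)+\delta(x)+\delta(x'),
\end{equation}
with a constant independent of $c_1$. To see this, suppose that the angle is a large multiple of the right-hand side. Then the two points of $\Sigma_{x'}$ at arclength $1/4$ from $x'$ lie on opposite sides of $\Sigma_x$, so the arcs meet. At a common point $z$, (\ref{arc}) gives
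\[
|Z(z)e_*(x)|+|Z(z)e_*(x')|\lesssim\delta(x)+\delta(x').
\]
By (\ref{p1}), the angle is $O(\delta(x)+\delta(x'))$, a contradiction.

Rotate the plane so that one line $T_x$ is horizontal. For small $c_1$, every $T_x$ with $x$ flat then has slope $b(x)\in[-\frac1{100},\frac1{100}]$, and $\Sigma_x$ contains a graph over $|x_1|\le1/4$. We orient $e_*$ to the right.

Let $\rho=\rho(N,p,M)\le c_1/100$ be a small constant, specified below, and let $\eps^2<\rho/2$. By (\ref{conc}) and (\ref{R0}), there is $x^*\in(\rho/2,\rho)$ such that the \emph{axis} $\{x_1=x^*\}$ satisfies
\begin{equation}\label{axis}
\int_{\text{axis}\cap B_{1/2}}wH^2+\int_{\text{axis}\cap B_{c_1}}wR_0^2\lesssim\eps\F.
\end{equation}
We identify a point of the axis with its height. For flat $x$, let $y(x)$ be the point where $\Sigma_x$ meets the axis. We have
\[
\operatorname{dist}(x',T_x)\lesssim|y(x)-y(x')|+\delta(x)+\delta(x')+c_1|b(x)-b(x')|.
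\]
We now fix $c_1$ so small that the last term can be absorbed in (\ref{nocross}). This gives
\[
|b(x)-b(x')|\le C\big(|y(x)-y(x')|+\delta(x)+\delta(x')\big).
\]
Let $\beta_0(y)$ be the infimum of $b(x)+C|y-y(x)|+C\delta(x)$ over flat $x$, truncated to $[-\frac1{100},\frac1{100}]$. Then $\beta_0$ is $C$-Lipschitz, and
\begin{equation}\label{beta0}
|\beta_0(y(x))-b(x)|\lesssim\delta(x)\quad\text{for flat }x.
\end{equation}

The bound (\ref{beta0}) is not sufficient where $\lambda$ is much larger than $d$, so we correct $\beta_0$ there. For $x,z\in P$, put
\[
m(x,z)=|\ell(z)-\ell(x)|+\frac{|Z(z)-Z(x)|+|\lambda(z)-\lambda(x)|}{\lambda(x)}.
\]
Let $\T$ be the set of flat points $y$ of the axis with the following two properties:
\begin{itemize}
\item $d(y)\le\lambda(y)$;
\item the interval $I_y=[y-\lambda(y),\,y+\lambda(y)]$ lies in $P$, and $m(y,\cdot)\le1/10$ on it.
\end{itemize}

\begin{lemma}\label{lem:T}
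We have
\begin{equation}\label{offT}
\int_{(\text{\rm axis}\cap B_{c_1})\setminus\T}w\lambda^2\lesssim\eps\F.
\end{equation}
There are Lipschitz functions $\beta\colon\R\to[-\frac1{100},\frac1{100}]$ and $Y\colon\R\to\R^N$, whose Lipschitz constants are at most some $K=K(N,p,M)$ independent of $\rho$, such that
\begin{equation}\label{by1}
|\beta-\beta_0|+|Y|\lesssim\lambda\quad\text{on }\text{\rm axis}\cap P,
\end{equation}
\begin{equation}\label{by2}
|\beta-b|+|Y-\sigma e_*|+\lambda\,(|\beta'|+|Y'|)\lesssim o\quad\text{a.e.\ on }\T.
\end{equation}
Here $o\ge0$ is a function on the axis with $\int wo^2\lesssim\eps\F$.
\end{lemma}

\begin{proof}
If $y$ is not flat, or if $d(y)>\lambda(y)$, then $\lambda(y)\lesssim R_0(y)$. Such points are covered by (\ref{axis}). For any other $y\notin\T$, there is a segment $I'_y\subset I_y$ that starts at $y$ and ends where $m(y,\cdot)$ first equals $1/10$. On it, $w$ and $\lambda$ are comparable to their values at $y$. The second case of (\ref{var}) gives $\lambda(y)^2\lesssim\int_{I_y'}H$, and hence
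\[
w(y)\lambda(y)^2\lesssim\frac1{\lambda(y)}\int_{I'_y}wH^2.
\]
If $z\in I_y'$, then $|y-z|\le\lambda(y)\approx\lambda(z)$. So Fubini's theorem and (\ref{axis}) give (\ref{offT}).

By Vitali's lemma, choose $y_j\in\T$ such that the intervals $\frac1{100}I_{y_j}$ are disjoint and the intervals $\frac1{20}I_{y_j}$ cover $\T$. Write $I_j=I_{y_j}$ and $\lambda_j=\lambda(y_j)$. Since $\lambda\approx\lambda_j$ on $I_j$, the intervals $I_j$ have bounded overlap. Choose $\zeta_j\ge0$ supported in $I_j$, with $|\zeta_j'|\lesssim1/\lambda_j$, with $\sum\zeta_j\le1$, and with $\sum\zeta_j=1$ near $\T$. Define
\[
\beta=\beta_0+\sum_j\zeta_j\,\big(b(y_j)-\beta_0\big),\qquad Y=\sum_j\zeta_j\,\sigma(y_j)e_*(y_j).
\]
Since $\delta(y_j)\le2\lambda_j$, (\ref{beta0}) shows that $|b(y_j)-\beta_0|\lesssim\lambda_j$ on $I_j$. Also $|\sigma(y_j)e_*(y_j)|\lesssim\lambda_j$. This proves the Lipschitz bounds and (\ref{by1}).

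Let $o_j=\osc_{I_j}Z+\osc_{I_j}\sigma$ and $o=\sum_jo_j\mathbf 1_{I_j}$. By (\ref{var}), $o_j\lesssim\lambda_j^{-1}\int_{I_j}H$. Thus $\int_{I_j}wo_j^2\lesssim\int_{I_j}wH^2$, and $\int wo^2\lesssim\eps\F$ by (\ref{axis}). On $I_j$ the determinant of $G$ is small, so $e_*$ and $b$ are Lipschitz functions of $Z$ there. On $\T$ we have $\sum\zeta_j=1$ and $\sum\zeta_j'=0$, and (\ref{by2}) follows.
\end{proof}

Fix $\rho$ so that $6K\rho\le1$. Then the segments
\[
L_a=\big\{\big(x_1,\;a+\beta(a)(x_1-x^*)\big):|x_1|<2\rho\big\},\qquad a\in\R,
\]
foliate the strip $|x_1|<2\rho$, and $(x_1,a)$ are bi-Lipschitz coordinates on it. Let $a(x)$ be the parameter of the segment through $x$. Set
\[
e=\frac{(1,\beta(a))}{\sqrt{1+\beta(a)^2}},\qquad S=\bigcup_{|a|<3\rho}L_a,\qquad S'=\bigcup_{|a|<2\rho}L_a.
\]
Then $\partial_ee=0$ and $B_\rho\subset S'\subset S\subset B_{c_1}$. We regard $\beta$ and $Y$ as functions of $x$ through $a(x)$.

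Let $x\in S$ be flat. By (\ref{beta0}), and by (\ref{by1}) at the point $y(x)\in\Sigma_x$,
\[
|\beta(y(x))-b(x)|+|Y(y(x))|\lesssim\delta(x).
\]
So, within the strip, $\Sigma_x$ stays at distance $O(\delta(x))$ from $L_{y(x)}$. Hence the interval
\[
J_x=\{a(z):z\in\Sigma_x,\ |z_1|<2\rho\},
\]
which contains $a(x)$ and $y(x)$, satisfies
\begin{equation}\label{J}
|J_x|\lesssim\delta(x),\qquad|\beta-b(x)|+|Y|\lesssim\delta(x)\ \text{ on }J_x.
\end{equation}
In particular,
\begin{equation}\label{le}
\lambda_e+|Y|\lesssim\min\{\delta,1\}\quad\text{on }S\cap P.
\end{equation}
At non-flat points this is trivial.

\subsection{Regular and irregular lines}
For $|a|<3\rho$, call $L_a$ \emph{regular} if $a\in\T$, $L_a\subset P$, and $m(a,\cdot)\le1/2$ on $L_a$. Otherwise call it \emph{irregular}. On $S\cap P$, define
\[
R=o(a)+\int_{L_a}H\ \text{ on regular lines},\qquad R=\min\{\delta,1\}\ \text{ on irregular lines}.
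\]

\begin{lemma}\label{lem:R}
We have $\int_SwR^2\,dx\lesssim\eps\F$, and a.e.\ in $S\cap P$,
\begin{equation}\label{Rb}
\Theta+|\sigma e-Y|+(\lambda_e+|Y|)\,(|\beta'|+|Y'|)\lesssim R.
\end{equation}
On a regular line, $\osc_{L_a}\sigma\lesssim R$.
\end{lemma}

\begin{proof}
Let $L_a$ be regular. On it, $w\approx w(a)$ and $\lambda\approx\lambda(a)$. By (\ref{le}) at the point $a$ of the axis, $\lambda_e+|Y|\lesssim\lambda$ on the whole line. So the first case of (\ref{var}) gives
\[
\osc_{L_a}Z+\osc_{L_a}\sigma\lesssim\int_{L_a}H.
\]
The quantity $\Theta$ is Lipschitz in $(Z,e)$ and vanishes for $e=e_*$. Thus (\ref{Rb}) follows from (\ref{by2}). By (\ref{short}),
\[
wR^2\lesssim w(a)o(a)^2+\int_{L_a}\varpi wH^2.
\]
Integrating in $a$, the regular lines contribute $O(\eps\F)$.

On an irregular line, (\ref{Rb}) follows from (\ref{le}). Let $x$ be a point of such a line $L_a$. If $x$ is not flat, or if $d(x)\ge\lambda(x)$, then $R(x)\lesssim R_0(x)$, and (\ref{R0}) applies. Otherwise $R(x)+\lambda_e(x)\lesssim\lambda(x)$. Move along $L_a$ from $x$, in both directions. As long as $m(x,\cdot)\le1/10$, we remain in $P$, and the first case of (\ref{var}) applies. There are two possibilities.
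\begin{itemize}
\item The value $1/10$ is reached. Then $\lambda(x)$ is bounded by a multiple of the integral of $H$ over the segment traversed, on which $w\approx w(x)$. By (\ref{short}), $w(x)\lambda(x)^2\lesssim\int_{L_a}\varpi wH^2$.
\item The value $1/10$ is not reached. Then $m(a,\cdot)\le1/2$ on $L_a$. As the line is irregular, $a\notin\T$. Moreover, $w(x)\lambda(x)^2\approx w(a)\lambda(a)^2$.
\end{itemize}
Integrating, and using (\ref{short}) and (\ref{offT}), completes the proof.
\end{proof}

\subsection{Rigidity of the flux}
An irregular line may pass through the facet, where no derivative of $\sigma$ is controlled. The next lemma bounds the oscillation of $\sigma$ on such a line all the same. It rests on the fact that $\sigma$ is divergence free and has almost maximal normal component on a level arc.

Fix $\zeta\in C_c^\infty(-2\rho,2\rho)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\rho,\rho]$. For $x\in P$, put
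\[
\Lambda_x(a)=\Big(\int_{L_a}\zeta(x_1)^2\,|\sigma-\sigma(x)|^2\Big)^{1/2},\qquad\Lambda(x)=\Lambda_x(a(x)).
\]

\begin{lemma}\label{lem:rigid}
$\displaystyle\int_{S'}w\Lambda^2\,dx\lesssim\eps\F$.
\end{lemma}

\begin{proof}
On regular lines, $\Lambda\lesssim R$ by Lemma \ref{lem:R}. Let $x\in S'\cap P$ lie on an irregular line. If $x$ is not flat, or if $|J_x|>\rho$, then $R(x)\approx1$, so again $\Lambda(x)\lesssim R(x)$. The same bound holds by (\ref{arc}) if $J_x$ is a single point. In the remaining case, $J=J_x$ is a nondegenerate subinterval of $(-3\rho,3\rho)$. Write
\[
\delta=\delta(x),\qquad\sigma^0=\sigma(x),\qquad s^0=s(x),\qquad\xi=\sigma^0\nu_*(x),\qquad\bar\Lambda=\fint_J\Lambda_x(a)\,da.
\]

Let $\mathbf n$ be the upward unit normal of $\Sigma_x$, or of $L_a$ with $a\in J$. By (\ref{J}), $\xi\otimes\mathbf n=\sigma^0+O(\delta)$. So the field $V=\zeta^2(\sigma-\sigma^0)^T\xi$ satisfies, on these curves,
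\begin{equation}\label{flux}
-2V\cdot\mathbf n=\zeta^2\Big(|\sigma-\sigma^0|^2-\big(|\sigma|^2-|\sigma^0|^2\big)+O\big(\delta|\sigma-\sigma^0|\big)\Big).
\end{equation}
On $\Sigma_x$ we have $|\sigma-\sigma^0|\lesssim\delta$ and $s\le\lambda^2\lesssim\delta^2$. Hence the flux of $V$ through $\Sigma_x$ is $O(\delta^2)$.

For $a\in J$, the region between $\Sigma_x$ and $L_a$ is covered by the lines with parameter in $J$. Also $|\divx V|\lesssim\zeta|\sigma-\sigma^0|$. By the divergence theorem, the flux of $V$ through $L_a$ is $O(\delta^2+\delta\bar\Lambda)$. This is valid for all $a\in J$ outside a null set independent of $x$. Indeed, a sequence of mollifications of $\sigma$ converges boundedly a.e.\ on almost every line, and everywhere on $\Sigma_x\subset P$.

Both on $P$ and on the facet, $|\sigma|^2-|\sigma^0|^2\le C(s-s^0)_+$. Integrating (\ref{flux}) over $L_a$ and using Young's inequality, we get
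\[
\Lambda_x(a)^2\lesssim\delta^2+\delta\bar\Lambda+h(a),\qquad h(a)=\int_{L_a}(s-s^0)_+.
\]
Take square roots and average over $J$. This gives $\bar\Lambda\lesssim\delta+\fint_J\sqrt h$. Therefore, for a.e.\ $x$,
\begin{equation}\label{Lam}
\Lambda(x)^2\lesssim\delta^2+h(a(x))+\Big(\fint_J\sqrt h\,da\Big)^2.
\end{equation}

It remains to bound $h$. Every line $L_a$ with $a\in J$ meets $\Sigma_x$. If it is regular, then $\lambda\lesssim\delta$ on all of it, so $h(a)\lesssim\delta^2$. If it is irregular, we use that $s>s^0$ implies $w>w(x)$. This gives
\[
w(x)h(a)\le k(a):=\int_{L_a}w\lambda^2.
\]
Put $k(a)=0$ for regular lines and for $|a|\ge3\rho$. By Lemma \ref{lem:R}, $\int k\,da\lesssim\eps\F$. Let $\mathcal M$ be the uncentered maximal operator on $\R$. Then (\ref{Lam}) becomes
\[
w(x)\Lambda(x)^2\lesssim w(x)R(x)^2+k(a(x))+\big(\mathcal M\sqrt k\,\big)(a(x))^2.
\]
Since $\mathcal M$ is bounded on $L^2(\R)$, integration over $S'$ finishes the proof.
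\end{proof}

\subsection{Proof of Proposition \ref{decay}}
Fix $\varphi\in C_c^\infty(-\rho,\rho)$ with integral $1$, and define
\[
Q(a)=\int_{L_a}\varphi(x_1)\,\sigma\nu\,dx_1,\qquad\bs=Y\otimes e+Q\otimes\nu.
\]
Let $V=(V_1,V_2)$ be a bounded divergence-free field. Test $\divx V=0$ with $\varphi(x_1)$ times a function of $a$. This gives
\[
\frac d{da}\int_{L_a}\varphi\,\big(V_2-\beta(a)V_1\big)\,dx_1=\int_{L_a}\varphi'\,V_1\,\big(1+\beta'(a)(x_1-x^*)\big)\,dx_1.
\]
Apply this to the rows of $\sigma-\sigma^0$, where $\sigma^0$ is a constant matrix. It shows that $Q$ has a Lipschitz representative. It also shows that, for a.e.\ $a$ and all $\sigma^0$,
\[
|Q-\sigma^0\nu|+|(Q-\sigma^0\nu)'|\lesssim\int_{L_a\cap\{|x_1|<\rho\}}|\sigma-\sigma^0|.
\]
Now take $\sigma^0=\sigma(x)$ and $a=a(x)$. Since $\nu'$ is parallel to $e$, we obtain, a.e.\ in $S'\cap P$,
\[
|Q-\sigma\nu|\lesssim\Lambda,\qquad|Q'|\lesssim\Lambda+\lambda_e|\beta'|.
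\]

The field $\bs$ is Lipschitz and depends only on $a$. Its derivative satisfies
\[
|\bs'\nu|\lesssim|Q'|+|Y||\beta'|,\qquad|\bs'|\lesssim|Q'|+|Y'|+|\beta'|.
\]
Combining these bounds with (\ref{Rb}) yields
\[
\Theta+|\sigma-\bs|+\lambda_e|\nabla e|+|(\partial_\nu\bs)\nu|+\lambda|\nabla\bs|\lesssim R+\Lambda\quad\text{a.e.\ in }S'\cap P.
\]
Apply Lemma \ref{lem:cac} with $\eta\in C_c^\infty(B_\rho)$ equal to $1$ on $B_{\rho/2}$. By Lemmas \ref{lem:R} and \ref{lem:rigid},
\[
\F(\eps^2)\le\F(\rho/2)\lesssim\int_{S'}w(R^2+\Lambda^2)\,dx\lesssim\eps\F.
\]
Thus (\ref{goal}) holds in every case. Together with (\ref{conc}), it gives $1-\eps^2\le C(N,p,M)\,\eps$, which is false for small $\eps$. \qed

\section{H\"older continuity of the gradient}\label{sec:end}
\subsection{The homogeneous system}
\begin{theorem}\label{hom}
Let $u$ be a weak solution in $B_{2R}$ with $f=0$ and $|Du|\le M$. There are $\alpha_1\in(0,1)$ and $C>0$, depending only on $N,p,M$, such that
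\[
\osc_{B_r}Du\le C(r/R)^{\alpha_1}\qquad\text{for }0<r\le R.
\]
\end{theorem}

\begin{proof}
By scaling, let $R=1$. Iterate Proposition \ref{decay} around a point $y\in B_{1/2}$, starting from (\ref{cac0}). For some $\alpha_0=\alpha_0(N,p,M)\in(0,1)$, this gives
\[
\int_{B_r(y)}wH^2\,dx\lesssim r^{2\alpha_0},\qquad r\le\tfrac12.
\]
The map $U=w^{p-1/2}Z$, extended by zero, is continuous. On $P$,
\[
|\nabla U|^2\lesssim w^{2p-1}\big(|DZ|^2+|\nabla\ell|^2\big)\lesssim wsE^2\le wH^2.
\]
By Morrey's Dirichlet growth theorem, $U$ is $\alpha_0$-H\"older continuous in $B_{1/4}$, with a controlled norm. Finally, $Du$ is obtained from $U$ by raising the modulus to the power $1/(p-\frac12)$. The claim follows with $\alpha_1=\alpha_0/\max\{1,p-\frac12\}$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and of the corollary}
\begin{proof}[Proof of Theorem \ref{main}]
By the remarks after Theorem \ref{known}, it suffices to work near a point where $Du=0$. By continuity, $|Du|\le1$ in a disc around that point. Let $B_R$, with $R\le1$ and arbitrary center, be contained in this disc. Let $v$ minimize
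\[
\int_{B_R}\Big(|Dv|+\frac{|Dv|^p}p\Big)\,dx\quad\text{in }u+W_0^{1,p}(B_R)^N.
\]
Then $v$ is a weak solution with zero force, and minimality gives $\fint_{B_R}|Dv|^p\le p+1$. By Theorem \ref{known} and scaling, $|Dv|\le M(N,p)$ in $B_{R/2}$. So Theorem \ref{hom} applies to $v$ with an exponent $\alpha_1=\alpha_1(N,p)$.

Test both systems with $u-v$ and subtract. The contribution of the one-Laplacian is nonnegative. Using the embedding $W_0^{1,1}\subset L^2$, we get
\[
\fint_{B_R}(|Du|+|Dv|)^{p-2}|Du-Dv|^2\,dx\le C\fint_{B_R}|f||u-v|\,dx\le C\|f\|_{L^q}R^{1-2/q}.
\]
By H\"older's inequality,
\[
\fint_{B_R}|Du-Dv|\,dx\le CR^\gamma,\qquad\gamma=\frac{1-2/q}{\max\{2,p\}},
\]
where $C$ now depends also on $\|f\|_{L^q}$. For $r\le R/4$, it follows that
\[
\fint_{B_r}|Du-(Du)_{B_r}|\,dx\le C(r/R)^{\alpha_1}+C(R/r)^2R^\gamma.
\]
Given a small $r$, choose $R=r^{(2+\alpha_1)/(2+\alpha_1+\gamma)}$. The right-hand side is then at most $Cr^\alpha$, with
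\[
\alpha=\frac{\alpha_1\gamma}{2+\alpha_1+\gamma}<1-\frac2q.
\]
Campanato's characterization of H\"older spaces completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Phi=(|Dv|-1)_+^{p'-1}Dv/|Dv|$, and let $\mathcal J$ be the rotation by $\pi/2$. The field $\Phi\in L^p_{\rm loc}$ is divergence free. Hence, on any disc compactly contained in $\Omega$, we have $\Phi\mathcal J=Du$ for some $u\in W^{1,p}$.

Where $Du\neq0$, we have $|Dv|=1+|Du|^{p-1}$. Where $Du=0$, we have $|Dv|\le1$. So $(Dv)\mathcal J$ is an admissible flux for $u$, and it is divergence free because $Dv$ is a gradient. Thus $u$ solves (\ref{eq}) with $f=0$. By Theorem \ref{main}, $\Phi$ is locally H\"older continuous. So is $|\Phi|^{p-2}\Phi=(|Dv|-1)_+Dv/|Dv|$.
\end{proof}

\end{document}
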